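\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\oc}{\mathscr{O}}
\newcommand{\jc}{\mathscr{J}}
\newcommand{\gc}{\mathscr{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
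\DeclareMathOperator{\cond}{cond}

\title[Very ampleness on threefolds]{Very Ampleness of Adjoint and Pluricanonical Bundles on Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Fujita's very ampleness conjecture for canonically polarized threefolds: if $X$ is a smooth complex projective threefold with $K_X$ ample, then $6K_X$ is very ample. When $K_X^3\geq 1500$ we show that $5K_X$ is very ample, and here $5$ cannot be replaced by $4$. Both results follow from a criterion of Reider type for adjoint bundles. It gives Fujita's conjecture for every polarized threefold $(X,L)$ with $L^3\geq 2$ such that $L-K_X$ is nef, or such that the Seshadri constants of $L$ are at least $1/3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the second half of the following conjecture \cite{Fuj87}. We work over $\CC$.

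\begin{conjecture}[Fujita]\label{fujita}
Let $L$ be an ample line bundle on a smooth projective variety $X$ of dimension $n$. Then $K_X+mL$ is globally generated for $m\geq n+1$, and very ample for $m\geq n+2$.
\end{conjecture}

Global generation was proved for threefolds by Ein and Lazarsfeld \cite{EL93} and for fourfolds by Kawamata \cite{Kaw97}. In arbitrary dimension there is the quadratic bound of Angehrn and Siu \cite{AS95} and the linear bound of Han \cite{Han26}, and a proof of the sharp bound is given in the recent preprint \cite{Ope26}.

Much less is known about very ampleness. It holds for surfaces by Reider's theorem \cite{Rei88}, and for some special classes of varieties, listed in \cite{Dao26}. Demailly \cite{Dem93} obtained effective bounds for $2K_X+mL$. The methods used for global generation also separate distinct points, but they do not readily separate tangent vectors; Fujita points this out for threefolds in \cite{Fuj94}.

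The basic case is $L=K_X$. On a surface with ample canonical bundle, $5K_X$ is very ample by Bombieri's theorem \cite{Bom73}. On a threefold, Conjecture \ref{fujita} predicts that $6K_X$ is very ample. It is known that $|5K_X|$ is birational \cite{CCZ07}. To our knowledge the best results towards an embedding are those of Lee \cite{Lee99}, by which $6K_X$ separates distinct points and $10K_X$ is very ample.

Our main theorem shows that on a threefold a failure of very ampleness is always caused by a very singular curve.

\begin{thmx}\label{main}
Let $X$ be a smooth projective threefold, $L$ an ample and $N$ a nef line bundle on $X$. Assume that either
\begin{enumerate}
\item[(a)] $m=5$ and $L^3\geq 2$, or
\item[(b)] $m=4$ and $L^3\geq 1500$.
\end{enumerate}
Then $M=K_X+mL+N$ is globally generated and separates distinct points. If $M$ fails to separate tangent vectors at a point $x$, then there is an irreducible curve $W$ through $x$ such that
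\[
\mult_xW>(m-2)\,L\cdot W\qquad\text{and}\qquad K_X\cdot W>L\cdot W .
\]
\end{thmx}

Each of the two inequalities yields a case of Fujita's conjecture.

\begin{corx}\label{cases}
Let $L$ be an ample line bundle with $L^3\geq 2$ on a smooth projective threefold $X$. Then $K_X+mL$ is very ample for all $m\geq 5$ in each of the following cases:
\begin{enumerate}
\item[(a)] $L-K_X$ is nef;
\item[(b)] the Seshadri constant satisfies $\epsilon(L,x)\geq \frac13$ for all $x\in X$. This holds for instance when $2L$ or $3L$ is globally generated.
\end{enumerate}
\end{corx}

In particular the pluricanonical case is settled, and Bombieri's constant works for all but a bounded family of threefolds.

\begin{thmx}\label{canonical}
Let $X$ be a smooth projective threefold with $K_X$ ample. Then $mK_X$ is very ample for every $m\geq 6$. If $K_X^3\geq 1500$, then $5K_X$ is very ample as well.
\end{thmx}

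There are such threefolds of arbitrarily large volume for which $|4K_X|$ is not even birational (Example \ref{sharp}). We do not prove Conjecture \ref{fujita} for all threefolds. The case $L^3=1$ is not treated, and we cannot exclude that a curve as in Theorem \ref{main} obstructs very ampleness.

The proof cuts down centres by vanishing theorems, as in \cite{EL93,AS95,Kaw97}, and measures its progress by a deficit, as in the work of Ein \cite{Ein97} and Helmke \cite{Hel97}. For a tangent vector we have to go past the log canonical threshold, up to the first multiplier ideal which is contained in the ideal of that vector. The centres which then appear need not be normal. Two estimates control them. Proposition \ref{onsurface} treats a curve lying on a surface centre, and is a local argument in the spirit of Sakai's proof of Reider's theorem \cite{Sak90}. Proposition \ref{genus} bounds the conductor of a curve centre by its canonical degree, and refines Kawamata's argument for the normality of minimal centres \cite{Kaw97}.

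\section{Technical Preliminaries}

\subsection{Definitions and Notations}
Line bundles are written additively, and snc means simple normal crossing. We write $\fl{D}$ and $\{D\}$ for the integral and fractional parts of a $\QQ$-divisor, and $I_Y$ for the ideal sheaf of a subscheme $Y$. Multiplier ideals are denoted by $\jc$; see \cite[Chapter 9]{Laz04}. The Seshadri constant of an ample line bundle $L$ at $x$ is
\[
\epsilon(L,x)=\inf_{W\ni x}\frac{L\cdot W}{\mult_xW},
\]
where $W$ runs over irreducible curves. It is at least $1$ if $L$ is globally generated \cite[Example 5.1.18]{Laz04}.

\subsection{Vanishing Theorems}
We use the theorems of Kawamata--Viehweg and Koll\'ar in the following forms; see \cite[Chapter 9]{Laz04} and \cite[Chapter 10]{Kol95}.

\begin{thm}[Kawamata--Viehweg]\label{KV}
Let $f:V\to X$ be a morphism of smooth projective varieties which is birational onto its image. Let $B\sim_\QQ K_V+\Delta+H$ be a line bundle, where $\Delta$ has snc support and coefficients in $[0,1)$. If $H$ is $f$-nef, then $R^1f_*B=0$. If $H$ is the pullback of an ample $\QQ$-divisor, then $H^1(X,f_*B)=0$.
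\end{thm}

\begin{thm}[Koll\'ar]\label{Kollar}
Let $h:V\to C$ be a surjective morphism from a smooth projective variety to a smooth curve. Let $B\sim_\QQ K_V+\Delta+h^*H$ be a line bundle, where $\Delta\geq 0$ and $H$ are $\QQ$-divisors and $\deg H>0$. Then $H^1\big(C,h_*(B\otimes\jc(\Delta))\big)=0$.
\end{thm}

\subsection{Conductors of Space Curves}
Let $W$ be an irreducible curve with normalization $\nu:\tW\to W$, and let $x\in W$. We denote by $\cond_xW$ the colength of the conductor of $\oc_{W,x}$ in the normalization of $\oc_{W,x}$.

\begin{lem}\label{conductor}
Assume that $W$ lies on a smooth threefold, and put $e=\mult_xW$. If $e\geq 4$, then $\cond_xW\geq\max\{e+3,\,2e-2\}$. If $W$ lies on a surface which is smooth at $x$, then $\cond_xW\geq e(e-1)$.
\end{lem}

\begin{proof}
The second claim is classical. For the first, let $\fm$ be the maximal ideal of $\oc_{W,x}$, let $R$ be the normalization of this ring, and put $c=\cond_xW$. Choose $w\in\fm$ with $\fm R=wR$. The conductor equals $wJ$ for an ideal $J\subset R$ of colength $c-e$, and
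\[
\CC+J\subset w^{-1}\fm\subset R .
\]
If $c-e\leq 2$, one of these inclusions is an equality, so $w^{-1}\fm$ is a ring. Then $\fm^2=w\fm$ and $\dim\fm/\fm^2=e>3$, which is impossible. Hence $c\geq e+3$.

The image of $w^{-1}\fm$ in $R/wR$ is a quotient of $\fm/\fm^2$. It contains $1$ and the image of $J$, which is a proper ideal of dimension at least $2e-c$. Thus $2e-c+1\leq 3$.
\end{proof}

\section{Cutting Down the Centres}

In this section $X$ is a smooth projective threefold and $M=K_X+mL+N$, with $L$ ample and $N$ nef. We assume that $M$ is not very ample. Fix a subscheme $Z$ of length at most $2$ such that $H^0(X,M)\to H^0(Z,M|_Z)$ is not surjective, and which is minimal with this property.

\begin{lem}\label{key}
Let $\fb\subset\fb^+$ be ideal sheaves such that $\fb\subset I_Z$, $H^1(X,\fb\otimes M)=0$, and $\fb^+/\fb$ has finite length. Then $\fb^+\subset I_Z$.
\end{lem}

\begin{proof}
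The space $H^0(\fb^+\otimes M)$ surjects onto $(\fb^+/\fb)\otimes M$, hence onto the image of $\fb^+\otimes M$ in $M|_Z$. If $\fb^+\not\subset I_Z$, then $\fb^++I_Z$ defines a proper subscheme of $Z$, to which restriction is surjective by minimality. Then restriction to $Z$ is surjective, a contradiction.
\end{proof}

Fix $a\in\{2,3\}$. To each point $p\in Z$ we attach an ideal $\fa_p$ cosupported at $p$ and a valuation $v_p$, and we fix a number $\beta_0$, as follows.
\begin{itemize}
\item If $Z$ is reduced, put $\fa_p=\fm_p$, $v_p=\mult_p$ and $\beta_0=3$.
\item Otherwise $Z$ is supported at one point $x$, and $I_Z=(z^2,y_1,y_2)$ in suitable local parameters. Put $\fa_x=(z^a,y_1,y_2)$ and $\beta_0=2+2/a$. Let $v_x$ be the monomial valuation with $v_x(z)=1/a$ and $v_x(y_i)=1$.
\end{itemize}
In both cases $v_p$ is the only Rees valuation of $\fa_p$, and $v_p(\fa_p)=1$. Its log discrepancy is $3$ in the first case and $2+1/a$ in the second. It follows that
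\begin{equation}\label{start}
\prod_p\fa_p\subset I_Z\qquad\text{and}\qquad \jc\Big(\prod_p\fa_p^{\beta_0}\Big)\subset I_Z .
\end{equation}
On any variety over $X$ where $\fa_p$ becomes invertible, $F_p$ denotes the effective divisor which it defines. The divisor $-F_p$ is nef over $X$.

\subsection{Layers and Deficits}

\begin{dfn}
A \emph{layer of cost $t<m$} is a pair of ideals $\fb\subset\fb^+$ of $\oc_X$ with $H^1(X,\fb\otimes M)=0$, together with an isomorphism $\fb^+/\fb\cong f_*B$. Here $f:V\to X$ is a morphism from a smooth projective variety, and $B$ is a line bundle with
\[
B\sim_\QQ K_V+\Delta-f^*(K_X+tL),
\]
where $\Delta$ has snc support and coefficients in $[0,1)$. The \emph{centre} of the layer is $f(V)$.

The layer is \emph{active} if $\fb\subset I_Z$ and $\fb^+\not\subset I_Z$. In that case a subsheaf of $f_*B$ is \emph{negligible} if its preimage in $\fb^+$ lies in $I_Z$. A \emph{deficit} of an active layer is a family of rational numbers $\beta_p\geq0$, indexed by $p\in Z\cap f(V)$, such that $f_*\big(B\otimes\jc(\Delta;\prod_p\fa_p^{\beta_p})\big)$ is negligible.
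\end{dfn}

By Lemma \ref{key}, the centre of an active layer has positive dimension. A deficit is never identically zero, because $f_*B$ is not negligible. By \eqref{start}, the pair $0\subset\oc_X$, with $V=X$ and $\Delta=0$, is an active layer of cost $0$ and deficit $\beta_0$. We call it the \emph{initial layer}.

For an effective $\QQ$-divisor $G$ on $V$, let $\gamma_p(G)$ be the largest $\gamma$ such that the pullback of $G$ to a log resolution of $\fa_p\oc_V$ is at least $\gamma F_p$. For $V=X$ we have $\gamma_p=v_p$.

\begin{proposition}\label{cut}
Consider an active layer of cost $t$ and deficit $(\beta_p)$, with $f$ birational onto its image. Let $G_0\sim_\QQ f^*L$ be effective, and let $0<c_0<m-t$ satisfy $c_0\gamma_p(G_0)>\beta_p$ whenever $\beta_p>0$. Then for every small rational $\varepsilon>0$ there are a divisor $G\sim_\QQ f^*L$ with $G\geq(1-\varepsilon)G_0$, a rational number $0<c\leq c_0$, and ideals
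\[
\fb^+=\fb_0\supset\fb_1\supset\dots\supset\fb_s\supset\fb
\]
with the following properties.
\begin{enumerate}
\item[(i)] Each $\fb_j\subset\fb_{j-1}$ is a layer of cost at most $t+c$, whose variety is a prime divisor on a birational model of $V$.
\item[(ii)] The last layer is active, with cost $t+c$ and deficit $\beta_p'=\max\{0,\beta_p-c\gamma_p(G)\}$.
\item[(iii)] If we start from the initial layer and the last centre is a surface $Y$, then the coefficient of $Y$ in $cG$ is a positive integer.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $f^*L$ is nef and big, there are a birational morphism $\mu:V'\to V$ and an snc divisor $\sum E_i$ on the smooth variety $V'$ as follows. The divisor contains the exceptional locus and the supports of $\mu^*\Delta$, $\mu^*G_0$ and the $F_p$. With $g=f\circ\mu$, the class $g^*L-\sum\delta_iE_i$ is ample for some rational $\delta_i>0$. Represent this class by a small multiple $A$ of a general very ample divisor, and define $G$ by
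\[
\mu^*G=(1-\varepsilon)\mu^*G_0+\varepsilon\Big(A+\sum\delta_iE_i\Big).
\]
Put $\Theta_u=\mu^*(\Delta+uG)$. For a general choice of the $\delta_i$, at each $u\in(0,m]$ at most one coefficient of $\fl{\Theta_u}$ jumps. Set
\[
B_u=\mu^*B+K_{V'/V}-\fl{\Theta_u}\sim_\QQ K_{V'}+\{\Theta_u\}-g^*\big(K_X+(t+u)L\big),
\]
and let $\fb(u)\subset\fb^+$ be the preimage of $g_*B_u\subset g_*B_0=f_*B$.

For $u\leq c_0$, Theorem \ref{KV} gives $R^1g_*B_u=0$ and $H^1(X,g_*B_u\otimes M)=0$, hence $H^1(X,\fb(u)\otimes M)=0$. Suppose that the coefficient of $E$ jumps at $u$. Then for $u'$ slightly smaller than $u$ we have
\[
\fb(u')/\fb(u)\cong g_*\big((B_u+E)|_E\big).
\]
By adjunction this is a layer of cost $t+u$, with boundary $\{\Theta_u\}|_E$.

Let $P=\sum\beta_pF_p$. For small $\varepsilon$ we have $c_0\mu^*G\geq P$, so $\fb(c_0)\subset I_Z$. Let $c$ be the least $u$ with $\fb(u)\subset I_Z$, and let $E$ be the divisor which jumps at $c$. The jumps in $(0,c]$ give the required chain, and its last layer is active. This proves (i) and (iii).

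It remains to check the deficit. Put $P'=\sum\beta'_pF_p$, so that $c\mu^*G+P'\geq P$. Since $g(E)$ is not a point, $E$ is not a component of any $F_p$. Therefore
\[
\fl{\Theta_c+P'}-E\geq\fl{\mu^*\Delta+P},
\]
and $g_*\big(\mu^*B+K_{V'/V}-\fl{\Theta_c+P'}+E\big)$ is negligible. As $-P'$ is $g$-nef, Theorem \ref{KV} shows that this sheaf surjects onto
\[
g_*\Big((B_c+E)|_E-\big\lfloor\{\Theta_c\}|_E+P'|_E\big\rfloor\Big).
\]
This proves (ii).
\end{proof}

We shall apply Proposition \ref{cut} to the initial layer, and call this the \emph{first cut}. If its centre is a surface $Y$, then its variety $E$ is the strict transform of $Y$, and we apply the proposition again. This \emph{second cut} gives an active layer whose variety is a curve $T$. In both cases we end with an active layer whose centre is a curve $W$. We call it the \emph{final layer}.

On $E$, the number $-F_p^2$ is the Samuel multiplicity of $\fa_p$ on $Y$. It equals $\mult_pY$ if $Z$ is reduced. If $Z$ is not reduced, it equals the positive integer
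\begin{equation}\label{defk}
k=a\,v_x(Y),
\end{equation}
as one sees by intersecting $Y$ with a general curve $y_1=c_1z^a$, $y_2=c_2z^a$. If $k=1$, then $Y$ is smooth at $x$. If $k\geq2$, then $Z\subset Y$.

\subsection{Layers Supported on a Curve}
Consider a layer whose centre is a curve $W$. Then $f=\nu\circ h$ with $h:V\to\tW$, and $\gc=h_*B$ is a vector bundle with $\fb^+/\fb\cong\nu_*\gc$. Assume $\gc\neq0$. Since $\nu_*\gc$ is a torsion-free $\oc_W$-module, the following hold.
\begin{enumerate}
\item[(C1)] If $\fb^+$ is principal at $p\in W$, then $W$ is smooth at $p$. Indeed, $(\nu_*\gc)_p\cong\oc_{W,p}$ is then a module over the normalization.
\item[(C2)] If $\fb^+\not\subset I_W$, then restriction of functions identifies $\nu_*\gc$ with an ideal of $\oc_W$. Thus $\gc=\oc_{\tW}(-\fd)$ for an effective divisor $\fd$, and this ideal is contained in the conductor.
\end{enumerate}
When $Z$ is not reduced, we say that $W$ is \emph{tangent} to $Z$ if there is $q\in\nu^{-1}(x)$ with $\ord_qz<\min_i\ord_qy_i$.

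\begin{proposition}\label{curve}
Consider an active layer of cost $t$ and deficit $(\beta_p)$ whose centre is a curve $W$. Put $\ell=L\cdot W$ and $b_p=\min\{\beta_p,1\}$.
\begin{enumerate}
\item[(i)] If $Z$ is reduced, then $(m-t)\ell\leq\sum_pb_p$.
\item[(ii)] If $Z$ is not reduced and $W$ is tangent to $Z$, then $(m-t)\ell\leq\min\{2,ab_x\}$ or $(m-t)\ell\leq\min\{1,5b_x\}$.
\item[(iii)] If $Z$ is not reduced and $W$ is not tangent to $Z$, then $(m-t)\ell\leq b_x\mult_xW$.
\end{enumerate}
\end{proposition}

\begin{proof}
For an effective $\QQ$-divisor $R$ on $\tW$, put $\gc_R=h_*\big(B\otimes\jc(\Delta+h^*R)\big)$. It has finite colength in $\gc$, and equals $\gc(-R)$ when $R$ is integral. Call $R$ \emph{sufficient} if $\nu_*\gc_R$ is negligible. We claim that
\begin{equation}\label{degree}
(m-t)\ell\leq\deg R\qquad\text{for every sufficient }R .
\end{equation}
Otherwise Theorem \ref{Kollar} gives $H^1(X,\nu_*\gc_R\otimes M)=0$. Lemma \ref{key}, applied to the preimage of $\nu_*\gc_R$ in $\fb^+$, then gives $\fb^+\subset I_Z$, a contradiction.

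The stalk of $\gc_R$ at a point depends only on the coefficient of $R$ there. Hence the minimum of two sufficient divisors is sufficient. Let $A_p$ be the divisor of $\fa_p$ on $\tW$. Then $\sum\beta_pA_p$ is sufficient by the definition of a deficit, and $\sum A_p$ is sufficient by \eqref{start}. So $\sum b_pA_p$ is sufficient.

(i) If $\fb^+\subset\fm_p$, the term $b_pA_p$ can be omitted. Otherwise $\deg A_p=1$ by (C1). Now apply \eqref{degree}.

(iii) In this case $\fa_x\oc_{\tW}=\fm_x\oc_{\tW}$, so $\deg A_x=\mult_xW$.

(ii) Let $q$ be as in the definition of tangency, and put $e_1=\ord_qz$. At $x$ we have $I_Z=\{\varphi:\ord_q\varphi>e_1\}$. In particular $I_W\subset I_Z$, so (C2) applies. Let $j$ be the coefficient of $q$ in $\fd$. Since the layer is active, $j\in\{0,e_1\}$, and $(e_1+1-j)q$ is sufficient.

If $j=0$, then $\fb^+$ is trivial at $x$, so $W$ is smooth there and $e_1=1$. Thus $\ord_q\fa_x\leq a$, and $\min\{2,ab_x\}\,q$ is sufficient.

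If $j=e_1$, then $\oc_{X,x}$ contains functions of every order $\geq e_1$ at $q$. Those of orders $e_1,\dots,2e_1-1$ are independent in $\fm_x/\fm_x^2$, so $e_1\leq3$. Those of orders $0,e_1,e_1+1,\dots,\ord_q\fa_x-1$ are independent modulo $\fa_x$, which has colength $a$. Hence $\ord_q\fa_x\leq e_1+a-1\leq5$, and $\min\{1,5b_x\}\,q$ is sufficient.
\end{proof}

The next estimate is the only source of information on $K_X\cdot W$.

\begin{proposition}\label{genus}
Assume that $Z$ is not reduced, that the final layer has cost $t$, and that its centre $W$ is singular at $x$. Then
\[
\cond_xW\leq(K_X+tL)\cdot W+2 .
\]
\end{proposition}

\begin{proof}
Let $\fb\subset\fb^+$ be the final layer. We first note that $\fb^+\not\subset I_S$ for every surface $S$ through $x$. Otherwise $\fb^+=I_S\cdot\fb'$ for some ideal $\fb'$. Since $\fb^+\not\subset I_Z$ and $\fm_x^2\subset I_Z$, the ideal $\fb'$ is trivial at $x$. So $\fb^+$ is principal at $x$, contrary to (C1).

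List the layers of the first cut. If there is a second cut, replace the last of them by the layers of the second cut. We get a chain of layers from $\oc_X$ down to $\fb$, all of cost at most $t$. Since $\fb\subset I_W$, one of them, say $\fb_*\subset\fb_*^+$, satisfies $\fb_*\subset I_W$ and $\fb_*^+\not\subset I_W$. Its centre contains $W$. If that centre were a surface $S$, this layer would precede the final one, and we would get $\fb^+\subset\fb_*\subset I_S$. So its centre is $W$.

Let $h:V\to\tW$, $B$, $\Delta$ and $t_*\leq t$ be the data of this layer. By (C2), $h_*B=\oc_{\tW}(-\fd)$ with $\deg\fd\geq\cond_xW$. We have
\[
B+h^*(K_{\tW}+\fd)\sim_\QQ K_V+\Delta+h^*\big(K_{\tW}+\fd-\nu^*(K_X+t_*L)\big).
\]
The direct image of the left side is $K_{\tW}$, whose $H^1$ is not zero. By Theorem \ref{Kollar}, $\deg(K_{\tW}+\fd)\leq(K_X+t_*L)\cdot W$, and the claim follows.
\end{proof}

\subsection{Curves on a Surface Containing the Tangent Vector}
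When the surface centre contains $Z$, there is a bound which does not involve the singularities of $W$.

\begin{proposition}\label{onsurface}
Assume that $Z$ is not reduced, and that the first cut has a surface $Y$ as centre, with $k\geq2$ in \eqref{defk}. Then the cost $t$ of the final layer satisfies
\[
m-t\leq\frac{k\,(2a+2-k)^2}{4a^2}.
\]
In particular $m-t\leq2$ if $a=2$, and $m-t\leq\frac{25}{12}$ if $a=3$.
\end{proposition}

\begin{proof}
Let $\pi:X'\to X$ be the resolution of the first cut, and let $D=cG$ be its divisor. The coefficient of $Y$ in $D$ is a positive integer. It equals $1$, since $I_Y\subset I_Z$ and the layer is active. Write $D=Y+D'$. The deficit $\beta_0-v_x(D)$ is positive, so
\[
\eta:=\beta_0-k/a>0 .
\]
The divisor $K_{X'/X}-\pi^*Y+E$ does not contain $E$; let $\Lambda$ be its restriction to $E$. The line bundle of the layer is $\Lambda-\fl{\pi^*D'}|_E$, and its isomorphism is given by restricting functions to $Y$.

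Let $\mu:E'\to E$ be the resolution of the second cut and $g:E'\to X$ the induced map. Put $\Lambda'=\mu^*\Lambda+K_{E'/E}$, and $P=\eta F_x$ on $E'$.

\emph{Claim. A germ $\varphi\in\oc_{X,x}$ whose restriction to $Y$ lies in $g_*(\Lambda'-\fl{P})$ belongs to $I_Z$.}

Indeed, on $E$ this restriction is a section of $\Lambda-\fl{\eta F_x}|_E$. By Theorem \ref{KV} it lifts to a germ
\[
\varphi'\in\pi_*\oc_{X'}\big(K_{X'/X}-\pi^*Y+E-\fl{\eta F_x}\big).
\]
The divisorial valuation $av_x$ appears on $X'$ with discrepancy $2a$. Hence $av_x(\varphi')\geq k+a\eta-2a=2$, that is, $\varphi'\in I_Z$. As $\varphi-\varphi'\in I_Y\subset I_Z$, the claim follows.

Let $c_2G_2$ be the divisor of the second cut, and put $\Sigma=g^*D'+c_2\mu^*G_2$. The line bundle of the final layer is $B_T=(\Lambda'-\fl{\Sigma}+T)|_T$, and its boundary is $\{\Sigma\}|_T$. The coefficient of $T$ in $\Sigma$ is a positive integer.

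Let $C_i$ be the components of $g^{-1}(x)$. Their intersection form is negative definite. Let $T^\natural$ be the combination of the $C_i$ with $(T+T^\natural)\cdot C_i=0$ for all $i$. Since $\Sigma\geq T$ and $\Sigma\cdot C_i=0$, the negativity lemma gives $\Sigma\geq T+T^\natural$.

Among all real combinations $Q$ of the $C_i$ with $Q\geq P-T^\natural$, take the one which minimizes $-Q^2$. Then $Q\cdot C_i\leq0$ for all $i$, with equality whenever $C_i$ appears in $Q-P+T^\natural$. So $Q$ is effective and rational, and $Q\cdot(Q-P+T^\natural)=0$. It follows that
\begin{equation}\label{hodge}
Q\cdot T=-Q\cdot T^\natural=Q\cdot(Q-P)=\Big(Q-\frac P2\Big)^2-\frac{P^2}{4}\leq\frac{k\eta^2}{4}.
\end{equation}

We have $\fl{\Sigma+Q}-T\geq\fl{P}$. By the claim, $g_*(\Lambda'-\fl{\Sigma+Q}+T)$ is negligible. Since $-Q$ is $g$-nef, Theorem \ref{KV} shows that this sheaf surjects onto $g_*B'_T$, where
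\[
B'_T=B_T-\big\lfloor\{\Sigma\}|_T+Q|_T\big\rfloor .
\]
Thus $g_*B_T'$ is negligible for the final layer. Moreover
\[
\deg(B'_T+g^*M)\geq\deg K_T+(m-t)\,g^*L\cdot T-Q\cdot T .
\]
If $m-t>Q\cdot T$, then $H^1(T,B'_T+g^*M)=0$, and Lemma \ref{key} contradicts the fact that the final layer is active. Hence $m-t\leq Q\cdot T$, and \eqref{hodge} gives the inequality. The last sentence follows because $k$ is an integer smaller than $2a+2$.
\end{proof}

\section{On the Conjecture of Fujita}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $M$ is not very ample, and let $Z$ be any subscheme as in the previous section. We show that $Z$ is not reduced, and that a curve with the stated properties passes through its support. This proves the theorem. Put
\[
(a,\kappa)=(3,\,1.15)\ \text{ if } m=5,\qquad (a,\kappa)=(2,\,1/9)\ \text{ if } m=4 .
\]
In both cases $a<\kappa^3L^3$. Below, $\varepsilon$ denotes positive errors which can be made as small as we wish.

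\medskip
\noindent\emph{Step 1. The two cuts.}
For $\sigma>0$, the requirement $v_p(s)\geq j\sigma$ for all $p\in Z$ imposes at most $a(j\sigma)^3/6+O(j^2)$ conditions on $s\in H^0(X,jL)$. So there is an effective $G_0\sim_\QQ L$ with $v_p(G_0)>1/\kappa$ for all $p$. Perform the first cut with $c_0=\kappa\beta_0<m$, keeping $v_p(G)>1/\kappa$. We get an active layer of some cost $t_1$, with deficit
\begin{equation}\label{first}
\beta_{1,p}=\max\{0,\beta_0-t_1v_p(G)\},\qquad t_1v_p(G)\geq t_1/\kappa .
\end{equation}

Suppose that its centre is a surface $Y$. Then also $t_1v_p(G)\geq v_p(Y)$. Put $P=\sum\beta_{1,p}F_p$ on $E$ and $\rho=\sqrt{-P^2}>0$. Since $L^2\cdot Y\geq1$, for rational $0<\gamma<1/\rho$ the class $L|_E-\gamma P$ has positive square and positive intersection with $L|_E$, so it is big. Thus the second cut can be made as soon as
\begin{equation}\label{room}
t_1+\rho<m ,
\end{equation}
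which we check in each case. Taking $\gamma$ close to $1/\rho$, we obtain $\theta\in(0,1)$ such that the final layer has deficit $(\theta\beta_{1,p})$ and cost
\begin{equation}\label{second}
t\leq t_1+(1-\theta)\rho+\varepsilon .
\end{equation}

\medskip
\noindent\emph{Step 2. The scheme $Z$ is not reduced.}
Suppose that it is, and put $u=t_1/\kappa\leq3$. If the first centre is a curve, Proposition \ref{curve}(i) gives
\[
m\leq\kappa u+2\min\{1,3-u\}\leq2\kappa+2<m,
\]
which is absurd.

So the first centre is a surface $Y$. Put $\mu_p=\mult_pY$ and $\lambda=\max_p\beta_{1,p}\sqrt{\mu_p}$, so that $\rho\leq\sqrt2\,\lambda$. At a point where the maximum is attained we have $0<\beta_{1,p}\leq3-\max\{u,\mu_p\}$, hence $\mu_p\in\{1,2\}$. As $\kappa<\sqrt2$, we get
\[
t_1+\sqrt2\,\lambda\leq\kappa\mu_p+\sqrt{2\mu_p}\,(3-\mu_p)\leq m-0.7 .
\]
So \eqref{room} holds. By \eqref{second} and Proposition \ref{curve}(i),
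\[
m\leq t_1+\sqrt2\,\lambda-\sqrt2\,\theta\lambda+2\min\{1,\theta\lambda\}+\varepsilon\leq m-0.7+(2-\sqrt2)+\varepsilon<m .
\]
This is again absurd.

\medskip
\noindent\emph{Step 3. The cost of the final layer.}
Now $Z$ is a tangent vector at $x$, and we drop the index $p$. Let $t$ and $\beta$ be the cost and deficit of the final layer, and put $b=\min\{\beta,1\}>0$. If there is only one cut, then $t\leq\kappa(\beta_0-b)$ by \eqref{first}. If there are two, then $\rho=\sqrt k\,\beta_1$, and
\[
t\leq\kappa(\beta_0-\beta_1)+\sqrt k\,(\beta_1-b)+\varepsilon,\qquad b\leq\beta_1\leq\beta_0-k/a .
\]
If $\sqrt k<\kappa$, that is, if $m=5$ and $k=1$, this is at most $\kappa(\beta_0-b)+\varepsilon$. Otherwise it is at most $\phi_k(b)+\varepsilon$, where
\[
\phi_k(b)=\kappa k/a+\sqrt k\,(\beta_0-k/a-b),\qquad k<2a+2 .
\]
For $m=5$ and $2\leq k\leq7$ we have $\phi_k(0)\leq\phi_4(0)=4.2$ and $\phi_k(1)\leq\phi_3(1)<2.31$. For $m=4$ we have $\phi_1(0)<2.56$, and $\phi_k(0)\leq\phi_2(0)<2.94$ for $2\leq k\leq5$. Since $\phi_k$ is affine, we obtain the following lower bounds for $m-t$:
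\begin{equation}\label{table}
\begin{array}{c|ccc}
 & \text{one cut} & k=1 & k\geq2\\ \hline
m=5 & 1.93+1.15\,b & 1.93+1.15\,b & 0.79+1.9\,b\\
m=4 & 11/3 & 1.44+b & 1.06+\sqrt2\,b
\end{array}
\end{equation}
The same estimates with $b=0$ bound $t_1+\rho$, and so establish \eqref{room}.

When $m=5$, all entries are at least $0.79+1.9\,b$. Hence
\begin{equation}\label{implication}
5-t\leq3b\ \Longrightarrow\ 5-t>2.15,\qquad\quad 5-t\leq5b\ \Longrightarrow\ 5-t>1.27 .
\end{equation}

\medskip
\noindent\emph{Step 4. The multiplicity of $W$.}
Let $W$ be the final centre. It contains $x$, since the layer is active. Put $\ell=L\cdot W$ and $e=\mult_xW$.

The curve $W$ is not tangent to $Z$. Indeed, Proposition \ref{curve}(ii) contradicts \eqref{implication} when $m=5$. When $m=4$ it contradicts \eqref{table}, which gives $4-t>\max\{1,2b\}$. So Proposition \ref{curve}(iii) applies:
\begin{equation}\label{mult}
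(m-t)\,\ell\leq b\,e .
\end{equation}

We claim that $m-t>3b$, except possibly when $m=4$ and $k=1$. If there is one cut, or if $m=5$ and $k=1$, this follows from \eqref{table}. Let $k\geq2$. For $m=5$, Proposition \ref{onsurface} gives $5-t\leq\frac{25}{12}<2.15$, and we conclude by \eqref{implication}. For $m=4$ it gives $1.06+\sqrt2\,b\leq2$. Then $b<\frac23$, so $(3-\sqrt2)b<1.06$, and the claim follows from \eqref{table}.

By \eqref{mult} we get $e>3\ell$. In the exceptional case we have $4-t>2b$, so $e>2\ell$. Thus $e>(m-2)\ell$ in all cases.

\medskip
\noindent\emph{Step 5. The canonical degree of $W$.}
Since $W$ is singular at $x$, Proposition \ref{genus} gives
\[
K_X\cdot W\geq\cond_xW-2-t\ell .
\]
We estimate the conductor by Lemma \ref{conductor}.

If $m=4$ and $k=1$, then $W$ lies on the surface $Y$, which is smooth at $x$. We have $e\geq2\ell+1\geq3$ and $t\leq2.56$. So $\cond_xW\geq2e\geq4\ell+2$, and $K_X\cdot W\geq1.44\,\ell$.

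In the other cases $e\geq3\ell+1\geq4$, so $\cond_xW\geq\max\{7,6\ell\}$. If $t<4$, this gives
\[
K_X\cdot W>\max\{7,6\ell\}-2-4\ell\geq\ell .
\]
If $t\geq4$, then $m=5$ and $0.79+1.9\,b\leq5-t\leq1$. Hence $b<\frac19$, and $e>7\ell$ by \eqref{mult}. Then $K_X\cdot W\geq2e-4-5\ell>9\ell-4>\ell$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cases}]
Apply Theorem \ref{main}(a) with $N=(m-5)L$. In case (a) no curve satisfies $K_X\cdot W>L\cdot W$. In case (b) no curve satisfies $\mult_xW>3\,L\cdot W$.
\end{proof}

\begin{rem}
In the same way, Theorem \ref{main}(b) shows that $K_X+4L$ is very ample when $L^3\geq1500$, provided that $L-K_X$ is nef or that $\epsilon(L,x)\geq\frac12$ for all $x$. We have not tried to optimize the number $1500$.
\end{rem}

\section{On Pluricanonical Embeddings}

\begin{proof}[Proof of Theorem \ref{canonical}]
By Riemann--Roch, $\chi(2K_X)=\frac12K_X^3-3\chi(\oc_X)$. So $K_X^3$ is even, and $K_X^3\geq2$. Take $L=K_X$. No curve satisfies $K_X\cdot W>L\cdot W$. Hence Theorem \ref{main}(a), with $N=(m-6)K_X$, shows that $mK_X$ is very ample for $m\geq6$. If $K_X^3\geq1500$, Theorem \ref{main}(b) shows that $5K_X$ is very ample.
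\end{proof}

\begin{example}\label{sharp}
Let $S\subset\mathbb{P}(1,1,2,5)$ be a general surface of degree $10$. It is smooth, $K_S=\oc_S(1)$ is ample, and $K_S^2=1$. The sections of $4K_S$ do not involve the variable of weight $5$, so the $4$-canonical map factors through the double cover $S\to\mathbb{P}(1,1,2)$. Let $X=S\times C$, where $C$ is a curve of genus $g\geq2$. Then $K_X$ is ample and $K_X^3=6(g-1)$, while $|4K_X|$ is not birational. So the multiple $5$ in Theorem \ref{canonical} cannot be lowered, however large the volume is.
\end{example}

\end{document}
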